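\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\pow}{pow}

\begin{document}

\title{Random Quotients of Hyperbolic Buildings are Asymptotically Ramanujan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two dimensional version of Friedman's second eigenvalue theorem. Consider the hyperbolic buildings whose vertex links are prescribed finite generalized polygons, and whose chambers have many sides relative to the size of the links. On a uniformly random finite quotient, the non trivial spectrum of every self adjoint Hecke operator, on cells of all dimensions, converges to its spectrum on the building.

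We also count the quotients asymptotically, show that their typical distance is optimal, and show that a condition on the number of sides is necessary.
\end{abstract}

\maketitle

\section{Introduction}

Graphs with an optimal spectral gap were first obtained from number theory, but by Friedman's theorem \cite{Fri} almost every regular graph comes within $o(1)$ of the Ramanujan bound. In higher dimensions, the known families of Ramanujan complexes are arithmetic quotients of affine buildings, attached to groups of absolute type $A$. It is natural to ask whether other buildings have quotients of the same spectral quality, and whether randomness can produce them.

Kamber \cite{Kam} set up a language for these questions which applies to any locally finite regular building. A single algebra $H$ acts on the cells of the building and of its quotients, and a quotient is measured by comparing the two actions. We show that for a large class of hyperbolic buildings, almost all quotients are asymptotically optimal in this sense.

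Let $k\ge5$, and let $W$ be the Coxeter group generated by $s_i$, $i\in\mathbb{Z}/k$, in which $s_is_{i+1}$ has finite order $m_i\ge2$ and the other pairs satisfy no relation. It is the reflection group of a hyperbolic $k$-gon. For each $i$ fix a finite thick building $L_i$ of type $W_i=\langle s_i,s_{i+1}\rangle$, that is, a generalized $m_i$-gon. We assume that every $s_j$-panel, in $L_{j-1}$ and in $L_j$, has $q_j+1$ chambers. Write $|L_i|$ for the number of chambers of $L_i$, and put $r=\max|L_i|$. Throughout, $N$ runs over the common multiples of the $|L_i|$.

\begin{defn}
Let $\X_N$ be the set of all $k$-tuples of partitions of $\{1,\dots,N\}$, into \emph{$s_i$-panels}, such that every $\{s_i,s_{i+1}\}$-residue has a color preserving isomorphism with $L_i$.
\end{defn}

We view $X\in\X_N$ as a complex made of $N$ hyperbolic $k$-gons, whose edges are the panels and whose vertex links are the $L_i$. The universal cover of each component is a building $B$ of type $W$ \cite{Tit,GP}. Conversely, every quotient of a building with these links by a torsion free, color preserving, cocompact lattice is of this form. For example, the $L_i$ may be any projective planes of the same order. If all $m_i=2$ and all $q_i=q$, there is only one such building, Bourdon's building $I_{k,q+1}$ \cite{Bou}.

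The Iwahori-Hecke algebra $H_\phi$, with basis $h_w$, $w\in W$, acts on functions on chambers. The all dimensional Hecke algebra $H$ of \cite{Kam} acts on functions on vertices, edges and chambers. It is generated by $H_\phi$ and the colored boundary and coboundary operators, and contains the adjacency operators and Laplacians. For $h\in H$ let $\|h\|_B$ be its norm on the $L_2$ functions on $B$, which depends only on $W$ and the $q_i$. Let $\|h\|_X$ be its norm on the non trivial space $L_2^{00}(X)$, which consists of the functions whose sum over the cells of each color is zero.

\begin{thm}\label{thm:main}
Assume $k\ge200r^6$, and let $X$ be uniformly distributed in $\X_N$. Then for every $h\in H$,
\[
\|h\|_X\longrightarrow\|h\|_B\qquad\text{in probability, as }N\to\infty .
\]
For $h\in H_\phi$ we have $\|h\|_X\le\|h\|_B+N^{-1/15}$ with probability $1-o(1)$.
\end{thm}

Applying the theorem to polynomials in $h$, we see that the spectrum of a self adjoint $h$ on $L_2^{00}(X)$ converges in the Hausdorff metric to its spectrum on $B$. We express this by saying that $X$ is \emph{asymptotically Ramanujan}.

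Part of the difficulty is that even the size of $\X_N$ is not evident. We determine it along the way.

\begin{thm}\label{thm:count}
If $k\ge200r^6$, then
\[
|\X_N|=(1+o(1))\prod_{i=1}^k\frac{(q_i+1)!^{\,N/(q_i+1)}\,\bigl(N/(q_i+1)\bigr)!}{|\Aut L_i|^{N/|L_i|}\,\bigl(N/|L_i|\bigr)!},
\]
where $\Aut$ denotes the color preserving automorphisms.
\end{thm}

As in the affine case \cite{Kam}, the spectrum controls gallery distances. Let $q_w$ be the number of chambers of $B$ at distance $w$ from a given one, and let $\omega=\lim_n\bigl(\sum_{l(w)=n}q_w\bigr)^{1/n}$ be the growth rate of $B$.

\begin{cor}\label{cor:distance}
Assume $k\ge200r^6$. With probability $1-o(1)$ the complex $X$ is connected, and from every chamber all but $o(N)$ chambers are at gallery distance $(1+o(1))\log_\omega N$. The diameter is at most $(2+o(1))\log_\omega N$.
\end{cor}

The constant $200r^6$ has not been optimized, but some hypothesis of this kind is needed.

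\begin{prop}\label{prop:short}
Let $k\ge6$ be even and $q+1\ge4^k$. Then the conclusion of theorem \ref{thm:main} fails for $I_{k,q+1}$.
\end{prop}

\subsection*{Related Works}

Ramanujan complexes were constructed in \cite{Li,LSV}, and further families appear in \cite{Fir,DMZ}. All of them rely on cases of the Ramanujan conjecture. Spectra in all dimensions are treated in \cite{Fir,Kam}.

Bordenave and Collins \cite{BC} extended Friedman's theorem to the whole group algebra of a free group, a property called strong convergence. Free products of finite groups are treated in \cite{BJ}, and strongly convergent permutation representations of limit groups are constructed in \cite{LM}. The closest work to ours is that of Magee, Puder and van Handel \cite{MPH}, on uniformly random covers of a closed surface. It builds on \cite{MP} and on the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTH}.

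We borrow several ideas. Expanding a relation in characters of $S_N$, and truncating the expansion, comes from \cite{MP,MPH}; see also \cite{Cas}. Section \ref{sec:trace} adapts the polynomial method of \cite{CGTH,MPH}. Lemma \ref{lem:powers} adapts the treatment of proper powers in \cite{MPH}, which de la Salle extended to hyperbolic groups. The reduction to nonnegative operators through rapid decay is due to Magee and de la Salle \cite{MS}. Lemma \ref{lem:moment} is a simple form of an estimate of Bordenave \cite{Bor}.

\subsection*{Context and Scope of the Work}

For a surface, the formula of Frobenius evaluates the characters of the relation exactly. A thick building branches along every edge, and we have no such formula. Nor is there a fixed group whose actions we are sampling, since even the universal cover may vary with $X$. The two main new ingredients address these points. The first is a bound on the angle between the stabilizers of two panel partitions, in every irreducible representation of $S_N$. The second is a curvature count, which bounds the number of primitive closed galleries with the exact constant.

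We use the spectral form of the Ramanujan property, and prove it in the limit, for each operator. We do not claim that a single finite $X$ satisfies $\|h\|_X\le\|h\|_B$ for all $h$.

\subsection*{Structure of the Work}

Part I describes $\X_N$ by independent gluings conditioned to close up, and expands the closing condition. Part II counts closed galleries and proves theorem \ref{thm:count}. Part III proves the remaining results. We assume $k\ge200r^6$ everywhere except in sections \ref{sec:gluing} and \ref{sec:short}. Implied constants may always depend on $L_1,\dots,L_k$.

\part{The Random Model}

\section{Buildings and Gluings}\label{sec:gluing}

\subsection*{Hecke Operators}

The operator $h_w$ sums a function over the endpoints of the galleries whose type is a fixed reduced word for $w$. We have $h_w^*=h_{w^{-1}}$, $h_s^2=q_s+(q_s-1)h_s$, and $h_wh_s=h_{ws}$ when $l(ws)>l(w)$. For $z=\sum z(w)h_w$ put
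\[
\tau(z)=z(1),\qquad\|z\|_1=\sum|z(w)|q_w,\qquad\|z\|_2^2=\tau(z^*z)=\sum|z(w)|^2q_w .
\]
The kernel of $z$ on $B$ is $z(C,C')=z(d(C,C'))$, where $d$ is the $W$-valued distance. The norm $\|\cdot\|_1$ is submultiplicative, and bounds the operator norm on $B$ and on every $X$. Call $z$ \emph{nonnegative} if all its coefficients are. Products of nonnegative elements are nonnegative.

The indicator of any chamber of $B$ generates a copy of the regular representation of $H_\phi$, with the norm $\|\cdot\|_2$, and these copies span a dense subspace. Hence $\|z\|_B$ is the norm of $z$ in the regular representation. In particular $\|z\|_2\le\|z\|_B=\lim_n\tau((z^*z)^n)^{1/2n}$.

Pull back a function on the cells of one color to the chambers, and rescale. Doing this for all colors gives an isometry $J$ from functions on cells into $2k+1$ copies of the functions on chambers. For $h\in H$, the operator $JhJ^*$ is a matrix over $H_\phi$, the same for $X$ and for $B$. Both $J$ and $J^*$ preserve the zero sum conditions. Therefore $\|h\|_X$ and $\|h\|_B$ are the norms of one matrix over $H_\phi$ in the two representations.

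\subsection*{Gluings}

Let $\Omega_i=L_i\times\{1,\dots,N/|L_i|\}$. We call its copies of $L_i$ \emph{vertices}. A \emph{gluing} consists of bijections $\sigma_i:\Omega_{i-1}\to\Omega_i$, $i=1,\dots,k$, where $\sigma_i$ maps $s_i$-panels onto $s_i$-panels. Write $\Pb_0,\E_0$ for independent uniform $\sigma_i$, and put
\[
t=\sigma_k\cdots\sigma_1\in\Sym(\Omega_0),\qquad Z_N=N!\,\Pb_0(t=1).
\]
A gluing is \emph{closing} if $t=1$. It then identifies all the $\Omega_i$ and defines a complex.

A closing gluing, together with a numbering of $\Omega_0$, is the same as an element of $\X_N$ together with an isomorphism of its $\{s_i,s_{i+1}\}$-chamber system with $\Omega_i$ for each $i$. The number of possible $\sigma_i$ is $(q_i+1)!^{\,N/(q_i+1)}(N/(q_i+1))!$. Thus
\begin{equation}\label{eq:count}
|\X_N|=Z_N\cdot(\text{the product in theorem \ref{thm:count}}).
\end{equation}
Let $\E$ denote expectation over $\X_N$. For every isomorphism invariant $F$ we also get
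\begin{equation}\label{eq:cond}
Z_N\,\E F=\E_0\bigl[F\cdot N!\,1_{t=1}\bigr].
\end{equation}

An \emph{entry} is an indicator $\xi_{x,x'}=1_{\sigma_ix=x'}$. Its \emph{edge} is the pair consisting of the $s_i$-panels of $x$ and $x'$. This edge has color $s_i$, and joins the vertices containing $x$ and $x'$. A \emph{centered entry} is $\xi_{x,x'}-1/N$.

The \emph{pattern} of a finite list of chambers of the $\Omega_i$ records their $L_i$ coordinates and which of them lie in a common vertex. Write $(n)_j=n(n-1)\cdots(n-j+1)$. Suppose a pattern has $V_i$ vertices in $\Omega_i$, and consider a product of entries on these chambers with $E_i$ distinct edges of color $s_i$. The number of lists with this pattern, and the expectation of the product, are respectively
\begin{equation}\label{eq:pattern}
\prod_i(N/|L_i|)_{V_i}\qquad\text{and}\qquad c\Big/\prod_i\bigl(N/(q_i+1)\bigr)_{E_i},
\end{equation}
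where $c\in[0,1]$ does not depend on $N$.

\begin{defn}
A \emph{loop} of length $\ell\ge1$ is a closed nearest neighbor walk $(i_j)_{j\in\mathbb{Z}/\ell}$ on $\mathbb{Z}/k$, with elements $w_j\in W_{i_j}$. An \emph{itinerary} $y$ for it is a choice, for each $j$, of chambers $y_j,y_j'$ in a common vertex of $\Omega_{i_j}$ with $d(y_j,y_j')=w_j$. Let $\xi_y$ be the product of the $\ell$ entries which say that $y_j'$ is glued to $y_{j+1}$.
\end{defn}

A cyclic word of length $n\ge1$ in the $s_i$ can be cut into reduced blocks, possibly empty, which are the $w_j$ of a loop of length at most $kn$. For a closing gluing, the closed galleries of this type correspond to the itineraries with $\xi_y=1$.

\section{The Angle Between Panel Stabilizers}

Let $V_\lambda$ be the irreducible representation of $S_N$ with character $\chi_\lambda$ and dimension $d_\lambda$. For a subgroup $K$ let $P_K$ be the projection onto the $K$-invariant vectors. We use the theorem of Liebeck and Shalev \cite{LS} that $\sum_{\lambda\vdash N}d_\lambda^{-1}$ is bounded.

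\begin{prop}\label{prop:angle}
Let $K,K'\subset\Sym(\Omega_i)$ be the stabilizers of the partitions into $s_i$-panels and into $s_{i+1}$-panels. On every $V_\lambda$,
\[
\|P_KP_{K'}\|\le N^{O(1)}d_\lambda^{-1/(32r^6)} .
\]
\end{prop}

\begin{proof}
Write $L=L_i$ and $m=N/|L|$. Let $G=\prod_{c\in L}\Sym(\{c\}\times\{1,\dots,m\})$. Put $D=d_\lambda^{1/12}$, and let $\Pi$ be the projection of $V_\lambda$ onto the sum of the irreducible $G$-subrepresentations of dimension at most $D$. We bound $P_K(1-\Pi)P_{K'}$ and $P_K\Pi$ separately.

\emph{Large constituents.} For $c\in L$ let $A_c\cong S_m$ act diagonally on the factors indexed by the $s_i$-panel of $c$, and trivially on the others. Then $A_c\subset K\cap G$. Define $A_c'\subset K'\cap G$ similarly. The two panels meet only in $c$. So an irreducible representation $\pi=\bigotimes\pi_c$ of $G$ has the form $U\otimes\pi_c\otimes U'\otimes U''$, where $A_c$ acts on the first two factors and $A_c'$ on the middle two.

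The product $P_{A_c}P_{A_c'}$ vanishes outside the $\pi_c^*$-isotypic parts of $U$ and $U'$. Up to multiplicity, we may therefore work in $\pi_c^*\otimes\pi_c\otimes\pi_c^*$. If $e$ is the invariant unit vector of two adjacent factors, then $|\langle e\otimes v,v'\otimes e\rangle|\le\|v\|\|v'\|/\dim\pi_c$. Hence $\|P_{A_c}P_{A_c'}\|\le1/\dim\pi_c$. Taking the best $c$ gives $\|P_{K\cap G}P_{K'\cap G}\|\le(\dim\pi)^{-1/r}$ on $\pi$, so
\[
\|P_K(1-\Pi)P_{K'}\|\le D^{-1/r}.
\]

\emph{Small constituents.} A double coset $G\sigma G$ is determined by its table $T=(T_{cc'})$, which counts the points with coordinate $c$ sent to points with coordinate $c'$. There are $N^{O(1)}$ tables. By Mackey's formula, the representation induced from $\pi$ has an endomorphism algebra of dimension at most $N^{O(1)}(\dim\pi)^2$. So $\pi$ occurs in $V_\lambda$ at most $N^{O(1)}\dim\pi$ times, and
\[
\operatorname{rank}\Pi\le N^{O(1)}\sum_{\dim\pi\le D}(\dim\pi)^2\le N^{O(1)}D^3\sum_\pi(\dim\pi)^{-1}\le N^{O(1)}D^3 .
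\]
The number $F(T)=\|\Pi\sigma\Pi\|\le1$ depends only on the table of $\sigma$. Let $p(T)$ and $p_K(T)$ be the probabilities of $T$ for $\sigma$ uniform in $S_N$ and in $K$. By Schur's lemma,
\begin{equation}\label{eq:schur}
\sum_Tp(T)F(T)^2\le\frac1{N!}\sum_\sigma\tr(\Pi\sigma\Pi\sigma^{-1})=\frac{(\operatorname{rank}\Pi)^2}{d_\lambda}\le N^{O(1)}d_\lambda^{-1/2}.
\end{equation}

Put $\bar T=N/|L|^2$ and $\delta=\max|T_{cc'}-\bar T|$. By Stirling's formula and $\log x\le x-1$,
\[
p(T)=\frac{m!^{\,2|L|}}{N!\prod T_{cc'}!}\ge N^{-O(1)}\exp\Bigl(-\sum T_{cc'}\log\frac{T_{cc'}}{\bar T}\Bigr)\ge N^{-O(1)}e^{-r^4\delta^2/N}.
\]
Since $K$ is transitive, each $T_{cc'}$ has mean $\bar T$ under $p_K$. Revealing $\sigma\in K$ one panel at a time gives a martingale with at most $N$ steps, each of size at most $2r$. Azuma's inequality gives $p_K(T)\le2e^{-\delta^2/(8r^2N)}$. Thus $p_K(T)\le N^{O(1)}p(T)^\theta$ with $\theta=1/(8r^6)$. Since $F\le F^{2\theta}$, \eqref{eq:schur} gives
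\[
\|P_K\Pi\|^2=\|\Pi P_K\Pi\|\le\sum_Tp_K(T)F(T)\le N^{O(1)}\sum_T\bigl(p(T)F(T)^2\bigr)^\theta\le N^{O(1)}d_\lambda^{-\theta/2}.
\]
The two bounds together prove the proposition.
\end{proof}

\section{Expansion of the Closing Condition}

We have $N!\,1_{t=1}=\sum_bD_b(t)$, where $D_b=\sum_{\lambda_1=N-b}d_\lambda\chi_\lambda$. We first truncate this sum.

\begin{prop}\label{prop:tail}
There is a constant $c_0$ with the following property. If $M\ge\ell\ge1$, $N\ge c_0M^4$, and $\xi$ is a product of at most $\ell$ entries, then
\[
\Bigl|\E_0\Bigl[\xi\sum_{b>M}D_b(t)\Bigr]\Bigr|\le N^{c_0\ell-M/2}.
\]
\end{prop}

\begin{proof}
Condition on $\xi=1$. The $\sigma_i$ remain independent. Let $\Omega_i'$ be the union of the vertices of $\Omega_i$ not involved in $\xi$, so that $|\Omega_i'|\ge N-r\ell$. Let $K_i,K_i'\subset\Sym(\Omega_i')$ be its two panel stabilizers. The law of $\sigma_i$ is left $K_i$-invariant, and the law of $\sigma_{i+1}$ is right $K_i'$-invariant. Identifying each $\Omega_i$ with $\{1,\dots,N\}$ and multiplying the expected matrices, we get
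\[
\bigl|\E_0[\chi_\lambda(t)\mid\xi=1]\bigr|\le d_\lambda\prod_{i=1}^{k-1}\|P_{K_i'}P_{K_i}\| .
\]
By Frobenius reciprocity, each constituent of $V_\lambda$ under $\Sym(\Omega_i')$ has dimension at least $d_\lambda N^{-r\ell}$. Since $k-1\ge5\cdot32r^6$, proposition \ref{prop:angle} bounds the right side by $N^{O(\ell)}d_\lambda^{-4}$.

Suppose the first column of $\lambda$ has length at least $N-M$. Then $V_\lambda$ is spanned by vectors each of which is alternating in some $N-M$ letters. These letters include a panel of $\Omega_1'$, so a transposition in $K_1$ negates the vector. Hence $P_{K_1}=0$ and $\lambda$ contributes nothing.

Every other $\lambda$ in the sum, or its transpose, contains a diagram with first row $n=\lceil\sqrt N\rceil$ and $M$ further boxes. Put $1,\dots,M$ in the first row, and any $M$ of the other $n$ numbers below. This shows $d_\lambda\ge\binom nM\ge N^{M/4}$. The total is therefore at most $N^{O(\ell)}\sum d_\lambda^{-3}\le N^{O(\ell)-M/2}\sum d_\lambda^{-1}$.
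\end{proof}

Next we describe the individual terms. For injective $b$-tuples $x,x'$ in $\Omega_0$, let $n_1$ be the number of $j$ such that $x_j'$ does not appear in $x$. Let $n_2$ be the number of $j$ such that $x_j'=x_{j'}$ for some $j'\ne j$.

\begin{lem}\label{lem:kernel}
Fix $b$. For large $N$ there is a kernel $\Theta$ with $\Theta(x,x')=O_b(N^{b-n_1-n_2/2})$ such that
\[
D_b(t)=\sum_{x^0,\dots,x^k}\Theta(x^0,x^k)\prod_{i=1}^k\prod_{j=1}^b\Bigl(\xi_{x_j^{i-1},x_j^i}-\frac1N\Bigr),
\]
where $x^i$ runs over the injective $b$-tuples in $\Omega_i$.
\end{lem}

\begin{proof}
The group $S_N\times S_b$ acts on the functions on injective $b$-tuples. By Pieri's rule, the isotypic component of $\lambda=(N-b,\mu)$ is $V_\lambda\otimes V_\mu$. Let $\Theta$ act on it as $d_\lambda/d_\mu$, for each $\mu\vdash b$, and as zero on the other components. Then $\Theta$ is real and symmetric, and $D_b(t)=\tr(t\Theta)$.

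These $V_\lambda$ do not occur on $(b-1)$-tuples. So a function in the image of $\Theta$, extended by zero to all tuples, has zero sum in each coordinate. Bijections preserve such functions, and their action on them is unchanged if we subtract $1/N$ from each matrix entry. This gives the formula.

Suppose $n_1=0$, so that $x'$ is obtained from $x$ by some $\pi\in S_b$. The hook length formula gives
\[
\Bigl(\frac{d_\lambda}{d_\mu}\Bigr)^2=\binom Nb^2\prod_c\varphi(c),\qquad\varphi(c)=\Bigl(\frac{N-b-c}{N-b-c+1}\Bigr)^2,
\]
where $c$ runs over the contents of the boxes of $\mu$. By $S_N$-invariance,
\[
\Theta(x,x')=\frac{\tr(\Theta\pi)}{(N)_b}=\binom Nb\frac1{b!}\sum_\mu d_\mu\chi_\mu(\pi)\prod_c\varphi(c).
\]
By Jucys's theorem \cite{Juc}, this is $\binom Nb$ times the coefficient of $\pi$ in $\prod_{j\le b}\varphi(J_j)$, where $J_j=\sum_{i<j}(i\,j)$. The $n$-th Taylor coefficient of $\varphi$ is $O((2/N)^n)$, and $\pi$ is not a product of fewer than $n_2/2$ transpositions. This proves the bound when $n_1=0$.

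Now use induction on $n_1$. Choose $j$ with $x_j'$ outside $x$. The sum of $\Theta(x,x')$ over all values of $x_j'$ is zero. At least $N-2b$ of its terms equal $\Theta(x,x')$, by invariance. There are at most $b$ other terms, and in each of them $n_1$ is smaller by one and $n_2$ is not smaller.
\end{proof}

\begin{lem}\label{lem:moment}
Consider a product of boundedly many entries and centered entries, with $E$ distinct edges. Suppose that $\iota$ of the centered factors have edges which share no panel with the edge of any other factor. Then its expectation is $O(N^{-E-\iota/2})$.
\end{lem}

\begin{proof}
By independence it suffices to treat one $\sigma_i$. Expand all the centered factors other than the $\iota$ given ones. A term in which $-1/N$ is chosen $m$ times retains $E'\ge E-\iota-m$ other edges. Its expectation is a bounded multiple of
\[
N^{-m-E'-\iota}\sum_{j=0}^\iota(-1)^{\iota-j}\binom\iota j\prod_{l<E'+j}\Bigl(1-\frac{l(q_i+1)}N\Bigr)^{-1}.
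\]
The coefficient of $N^{-n}$ in the product is a polynomial in $j$ of degree at most $2n$. The alternating sum annihilates it when $2n<\iota$.
\end{proof}

\part{Closed Galleries}

\section{Primitive Galleries}

Call a closed gallery in $X$ \emph{primitive} if its class in the fundamental group is not of the form $\delta^d$ with $d\ge2$. In particular the class is not trivial. For a word $f$ in the $s_i$, let $\prim(f)$ be the number of primitive closed galleries of type $f$, and let $q_f$ be the product of the parameters of its letters.

\begin{prop}\label{prop:prim}
We have $Z_N\to1$, and $\limsup_N\E\prim(f)\le q_f$ for every word $f$.
\end{prop}

By \eqref{eq:count}, the first statement is theorem \ref{thm:count}. In this section constants may depend on $f$ and $b$.

\subsection*{Reduction to a Shortest Loop}

The number $\prim(f)$ is invariant under rotations of $f$ and under braid moves, and
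\[
\prim(ssf)=q_s\prim(f)+(q_s-1)\prim(sf).
\]
The numbers $q_f$ satisfy the same relations. By induction on the length, we may assume that no sequence of rotations and braid moves produces two equal adjacent letters. If all the letters lie in one $W_i$ then $\prim(f)=0$, so we exclude this case too. Among the loops obtained by cutting the cyclic word $f$ into blocks, fix one of minimal length $\ell$.

No itinerary backtracks. Indeed, if two consecutive edges coincide and have color $s$, then the block between them is empty or equal to $s$. It can be merged with its neighbors, which either shortens the loop or puts all of $f$ in one $W_i$.

Call an entry \emph{internal} to an itinerary $y$ if both its chambers lie in vertices visited by $y$. Define $\psi_y=1$ if some closing gluing, with the same internal entries as the given gluing, realizes $y$ as a primitive closed gallery. Otherwise put $\psi_y=0$. Then $\psi_y$ is a polynomial in the internal entries, with boundedly many terms and bounded coefficients. For closing gluings,
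\begin{equation}\label{eq:major}
\prim(f)\le\sum_y\xi_y\psi_y .
\end{equation}

\subsection*{Diagrams}

A \emph{diagram} consists of an itinerary $y$ and tuples $x^0,\dots,x^k$ as in lemma \ref{lem:kernel}, with $b\ge1$. In order to treat $Z_N$ we also allow $y$ to be absent, and then $\xi_y\psi_y=1$. The sequences $x_j^0,\dots,x_j^k$ are the \emph{strands}.

Form a graph from the vertices and the distinct edges used by the itinerary and the strands. Let strand $j'$ follow strand $j$ when $x_j^k=x_{j'}^0$. This arranges the strands into cycles and $n_1$ open chains. Close each chain with a new \emph{auxiliary} edge, and call the resulting graph $Y$. The other edges are \emph{real}. The strands now form closed non backtracking walks in $Y$, which we call \emph{circuits}. Every vertex has degree at least $2$.

Different passages of circuits through a vertex occupy different chambers, so there are at most $r$ of them. They also use different pairs of half edges. This is because two panels of different colors in $L_i$ share at most one chamber, and an auxiliary edge is traversed only once. In particular a vertex of degree $2$ carries at most one passage.

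An entry of a strand is \emph{blocked} if it has the same edge as an entry of $y$ and is incompatible with it. Its centered value is $-1/N$ whenever $\xi_y=1$.

\begin{lem}\label{lem:follow}
If the itinerary and a circuit run together along more than $k/2$ consecutive real edges, in either direction, then one of the entries of the circuit on these edges is blocked.
\end{lem}

\begin{proof}
Take $n=\lfloor k/2\rfloor+1$ such edges, with colors $t_1,\dots,t_n$, and number the vertices between them $1,\dots,n-1$. At vertex $j$ the circuit occupies a chamber $C_j$ which is in the $t_j$-panel of $y_j$ and in the $t_{j+1}$-panel of $y_j'$. Hence $w_j=\epsilon_j\epsilon_j'$, where $\epsilon_j=d(y_j,C_j)\in\{1,t_j\}$ and $\epsilon_j'=d(C_j,y_j')\in\{1,t_{j+1}\}$.

If nothing is blocked, then $\epsilon_{j-1}'=\epsilon_j$ for $1<j<n$. Both are trivial, since otherwise $f$ could be brought to a word containing $t_jt_j$. Move $\epsilon_1$ and $\epsilon_{n-1}'$ to the blocks at the two ends. The $n-1$ blocks are now empty, so these $n$ steps can be replaced by $k-n<n$ steps in the other direction around $\mathbb{Z}/k$. This contradicts minimality.
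\end{proof}

A \emph{branch vertex} is a vertex of degree at least $3$. An \emph{arc} is a path of length at least $2$ which is traversed by a circuit, whose ends are branch vertices and whose inner vertices have degree $2$. The circuits traverse each arc exactly once. The itinerary either traverses the whole arc or avoids its interior.

Call a real edge \emph{isolated} if it lies on an arc avoided by the itinerary and is not its first or last edge. We also call isolated the real edges of a circle component of $Y$ avoided by the itinerary. Such an edge shares no panel with any other entry of the diagram, or with any internal entry.

For a circuit let $j$ be its number of strands, $a$ its number of arcs, $\beta$ its number of blocked entries and $\iota$ its number of isolated edges. Summing over circuits, $b=\sum j$ and $n_2\ge\sum(j-1)$. By \eqref{eq:pattern} and lemmas \ref{lem:kernel} and \ref{lem:moment}, the diagrams of a given pattern contribute $O(N^\Delta)$ to $\E_0[D_b(t)\sum_y\xi_y\psi_y]$, where
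\begin{equation}\label{eq:delta}
\Delta=\chi(Y)+\sum_{\text{circuits}}\Bigl(\frac{j+1}2-\beta-\frac\iota2\Bigr).
\end{equation}
Here the factor $N^{-n_1}$ is accounted for by the auxiliary edges in the Euler characteristic $\chi(Y)$.

\begin{lem}\label{lem:curvature}
We have $\Delta\le0$. If $\Delta=0$, then the following hold.
\begin{enumerate}
\item The itinerary is present and visits every vertex, and every strand is closed.
\item Every edge of a strand is also used by the itinerary or by another strand.
\item After a disc is attached along each strand, the class of the itinerary is a proper power.
\end{enumerate}
\end{lem}

\begin{proof}
Delete the interiors of the arcs. A remaining component which contains a branch vertex is a \emph{cluster}. Suppose a cluster has $v$ branch vertices, $e$ arc ends and Euler characteristic $\chi$. With degrees taken in $Y$, put
\[
\kappa=\sum_{\text{vertices}}\frac{\deg-2}2=\frac e2-\chi,\qquad\eta=\kappa-\frac e4=\frac e4-\chi=\frac{\kappa-\chi}2 .
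\]
Summing over clusters gives $-\chi(Y)=\sum\eta+\sum a/2$.

The circuits pair up the arc ends at a cluster, so $e$ is even. Also $\kappa\ge v/2>0$, so $e\ge4$ if the cluster is a tree. It follows that $\eta\ge0$, with equality only for a tree with $e=4$ and $\kappa=1$. Call such a cluster \emph{flat}. Any other cluster has $\eta\ge1/2$ and $\eta\ge(v-2)/4$, hence $\eta\ge v/8$. Let $p$ be the number of passages of a circuit through branch vertices of non flat clusters. Then $\sum p\le8r\sum\eta$, and therefore
\begin{equation}\label{eq:pay}
-\Delta\ge\frac12\sum_{\text{clusters}}\eta+\sum_{\text{circuits}}\Bigl(\frac a2+\beta+\frac\iota2+\frac p{16r}-\frac{j+1}2\Bigr).
\end{equation}

Inside a cluster a circuit meets only branch vertices. So it has at most $p$ edges in non flat clusters. A flat cluster is a tree with at most two branch vertices, so the circuit crosses it by at most one edge. We charge that edge to the preceding arc. By lemma \ref{lem:follow}, an arc traversed by the itinerary, with $\beta'$ blocked entries, then accounts for at most $(\beta'+1)(k/2+1)$ edges. Any other arc accounts for its isolated edges and at most three more. Counting real edges gives
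\begin{equation}\label{eq:length}
jk\le(a+\beta)(k/2+1)+\iota+p .
\end{equation}
This also holds for a circle component: either all its real edges are isolated, or lemma \ref{lem:follow} applies to it.

If $j\ge2$, then \eqref{eq:length} and $k+2\ge16r$ give
\[
\frac a2+\beta+\frac\iota2+\frac p{16r}\ge\frac{jk}{k+2}>\frac{j+1}2 .
\]
If $j=1$ and $a+\beta\le1$, then $\iota+p\ge k/2-1>16r$, and the summand in \eqref{eq:pay} is again positive. If $j=1$ and $a+\beta\ge2$ the summand is nonnegative, and vanishes only if $a=2$ and $\beta=\iota=p=0$. Thus $\Delta\le0$.

Suppose $\Delta=0$. Then all clusters are flat, and every circuit has $j=1$, $a=2$ and $\beta=\iota=0$. Both of its arcs are traversed by the itinerary, since otherwise $k\le(k/2+1)+3$. If a circuit crosses a flat cluster by an edge, then the cluster is this single edge, with two arc ends at each vertex. So the other crossing of the cluster uses the same edge. In particular there are no auxiliary edges. This proves (1) and (2).

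Attach the discs and collapse the clusters, which are trees. Each disc becomes a bigon, and exactly two corners of bigons meet at each vertex. The result is connected, so it is a cyclic chain of bigons, with fundamental group $\mathbb{Z}$.

The itinerary cannot reverse its direction along the chain. To return along the same arc it would have to backtrack in a tree. To return along the other arc of the same corner it would have to follow a circuit for at least $k-1$ edges, contrary to lemma \ref{lem:follow}. Since it traverses both arcs of each bigon, it goes around at least twice. This proves (3).
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:prim}]
By proposition \ref{prop:tail} we may replace $N!\,1_{t=1}$ by $\sum_{b\le M}D_b(t)$, for a large fixed $M$, with error $o(1)$. We have $D_0=1$. Without an itinerary every diagram has $\Delta<0$, so $Z_N\to1$.

Now use \eqref{eq:cond} and \eqref{eq:major}. Consider a pattern with $b\ge1$ and $\Delta=0$, and let $E$ be its number of edges. Expand the centered entries. By (1) they are all internal. If they all equal $1$ in a closing gluing, then every strand bounds a chamber, and by (3) the gallery $y$ is not primitive. So the term in which $-1/N$ is never chosen vanishes when multiplied by $\xi_y\psi_y$.

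By (2), choosing $-1/N$ in $m\ge1$ places removes at most $\lfloor m/2\rfloor$ edges. Hence the expectation is $O(N^{-E-1})$ rather than $O(N^{-E})$, and the pattern contributes $O(1/N)$. Thus every $b\ge1$ contributes $o(1)$.

It remains to bound $\E_0\sum_y\xi_y\psi_y$. The graph traced by $y$ has all degrees at least $2$. If its Euler characteristic is negative, its pattern contributes $O(1/N)$. If it is a circle traversed more than once, then $\psi_y=0$. Otherwise its $\ell$ edges are distinct, and $\E_0\xi_y\le(1+o(1))N^{-\ell}$. There are $N^\ell q_f$ itineraries, so the total is at most $q_f+o(1)$.
\end{proof}

\section{Proper Powers and Bounds on Hecke Operators}

Give each chamber the metric of a fixed hyperbolic polygon with angles $\pi/m_i$. Then $B$ is $\mathrm{CAT}(-1)$ \cite{GP}, and quasi-isometric to its graph of chambers. All constants here are uniform over the buildings with the given links.

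Translation lengths of non trivial deck transformations are bounded below. Indeed, a ball of small fixed radius lies in the open star of a vertex, and distinct vertices of one color have disjoint open stars.

For $w\ne1$ a closed gallery of reduced type $w$ is not null homotopic. Let $\pow(w)=\tr h_w-\prim(w)$ count the non primitive ones, and put $\pow(1)=0$.

\begin{lem}\label{lem:powers}
Let $z\ne0$ be self adjoint and nonnegative, let $\rho=\|z\|_B$, and let $n\ge2$. There is a nonnegative $g\in H_\phi$ with $\|g\|_2\le n^{O(1)}$ such that for every $X$,
\[
\sum_wz^n(w)\pow(w)\le n^{O(1)}\rho^n\sum_wg(w)^2\prim(w).
\]
The constants depend on $z$.
\end{lem}

\begin{proof}
We may assume that $X=\Lambda\backslash B$ is connected. The left side is the sum of $z^n(C,\gamma C)$ over the $\Lambda$-orbits of pairs $(C,\gamma)$, where $\gamma=\delta^d$ with $\delta$ primitive and $d\ge2$. Only $d=O(n)$ can contribute.

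Let $C_0$ be a chamber containing the projection of the center of $C$ to the axis of $\delta$. Consider the sequence
\[
C,\quad C_0,\quad\delta C_0,\quad\delta^2C_0,\quad\gamma C_0,\quad\gamma C .
\]
By $\mathrm{CAT}(-1)$ comparison and the lower bound on translation lengths, the sum of the consecutive distances exceeds the distance between the ends by $O(1)$. So each term is within $O(1)$ of the geodesic from its predecessor to $\gamma C$. A path of at most $n$ bounded steps passes within $O(\log n)$ of every point of the geodesic between its ends \cite[III.H.1.6]{BH}. Applying this four times, every such path from $C$ to $\gamma C$ visits, in order, the balls of gallery radius $R=O(\log n)$ around the four middle chambers.

Put $A=\sum_{l(w)\le R}h_w$ and $g=A\bigl(\sum_{m=0}^n\rho^{-m}z^m\bigr)A$. Then $g$ is self adjoint and nonnegative, and $\|g\|_B\le n^{O(1)}$. Cutting the paths at the four visits bounds $\rho^{-n}z^n(C,\gamma C)$ by the product of the values of $g$ on the five consecutive pairs. The kernel $g$ is symmetric, $\Lambda$-invariant and at most $n^{O(1)}$. Hence
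\[
z^n(C,\gamma C)\le n^{O(1)}\rho^n\,g(C,C_0)^2\,g(C_0,\delta C_0)^2 .
\]
Sum over $d$, then over $C$ using $\sum_Cg(C,C_0)^2=\|g\|_2^2$, and finally over the orbits of $(C_0,\delta)$. These orbits correspond to the primitive closed galleries.
\end{proof}

\begin{cor}\label{cor:powers}
For $z$ as above, $\limsup_N\sum_wz^n(w)\E\pow(w)\le n^{O(1)}\rho^n$. For every $w\ne1$ we have $\E\tr h_w=O_w(1)$.
\end{cor}

\begin{proof}
The first claim follows from the lemma and proposition \ref{prop:prim}, as $\sum g(w)^2q_w=\|g\|_2^2$. For the second take $z=1+h_w+h_w^*$ and $n=2$.
\end{proof}

The next bound is a hyperbolic counterpart of the bounds on Hecke operators in \cite{Kam}. Its proof is the argument for rapid decay in hyperbolic groups \cite{Har,Jol}.

\begin{lem}\label{lem:RD}
If $z\in H_\phi$ is supported on elements of length at most $n$, $n\ge1$, then $\|z\|_B=O(n^{3/2})\|z\|_2$.
\end{lem}

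\begin{proof}
Put $z_0=z$. It suffices to prove $\tau(z_0z_1z_2)=O(n^{3/2})\prod\|z_i\|_2$, and we may assume that the $z_i$ are nonnegative. Fix $C_0$. With indices modulo $3$, we have $\tau(z_0z_1z_2)=\sum_{C_1,C_2}\prod_iz_i(C_i,C_{i+1})$.

For each triple choose a chamber $D$ at bounded distance from minimal galleries joining all three pairs. Let $x_i=d(D,C_i)$. Then $l(x_0),l(x_1)\le n+O(1)$, and we restrict $x_0,x_1$ to this range. Moving $D$ to the gallery from $C_i$ to $C_{i+1}$ shows that
\[
d(C_i,C_{i+1})=(ex_i)^{-1}(e'x_{i+1}),
\]
where $e,e'$ have bounded length and the lengths of the two factors add. Let $M_i(x_i,x_{i+1})$ be $(q_{x_i}q_{x_{i+1}})^{1/2}$ times the sum of $z_i((ex_i)^{-1}e'x_{i+1})$ over all such $e,e'$.

There are $q_{x_0}q_{x_1}q_{x_2}$ choices of $(D,C_1,C_2)$ with given $x_i$. Hence
\[
\tau(z_0z_1z_2)\le\tr(M_0M_1M_2)\le\prod\|M_i\|_{HS}.
\]
An element of the hyperbolic group $W$ has $O(1)$ geodesic prefixes, and $O(1)$ geodesic suffixes, of each length. Each $M_i$ has $x_0$ or $x_1$ as an index. Therefore $\|M_i\|_{HS}^2=O(n)\|z_i\|_2^2$.
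\end{proof}

\part{Spectrum of Operators}

\section{The Trace Expansion}\label{sec:trace}

Let $\tr_0$ be the trace on the functions on chambers with zero sum, so that $\tr_0h_w=\tr h_w-q_w$.

\begin{prop}\label{prop:trace}
There is a linear functional $u$ on $H_\phi$ with the following property. Let $z\ne0$ be self adjoint and $I=[-\|z\|_1,\|z\|_1]$. The map $f\mapsto u(f(z))$ on polynomials extends to a distribution $\nu_z$ on $I$, of order at most $14$. For all smooth $f$,
\[
Z_N\,\E\tr_0f(z)=N\tau(f(z))+\nu_z(f)+O_z\bigl(\|f\|_{C^{14}}/N\bigr).
\]
\end{prop}

\begin{proof}
Let $f$ be a polynomial of degree at most $n\ge1$ with $|f|\le1$ on $I$. Then $f(z)$ is supported on elements of length $O(n)$, and $\|f(z)\|_1\le e^{O(n)}$. Write each $\tr h_w$, $w\ne1$, as $\sum_y\xi_y$ for a loop of length $O(n)$. Apply \eqref{eq:cond}, and proposition \ref{prop:tail} with $M$ a large multiple of $n$. For $N\ge N_0$, where $N_0$ is a large multiple of $n^4$, this gives
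\[
Z_N\,\E\tr_0f(z)=R(N)+O(1/N),
\]
where $R(N)$ is the contribution of the terms $D_b$ with $b\le M$.

For $\lambda=(N-b,\mu)$, the dimension $d_\lambda$ is a polynomial in $N$ of degree $b$. The character $\chi_\lambda(t)$ is a polynomial, independent of $N$, in the numbers of fixed points of the $t^j$. It has degree $b$ when the $j$-th of these has weight $j$ \cite[I.7]{Mac}. The fixed points of $t^j$ are counted by the itineraries of a loop of length $jk$. So \eqref{eq:pattern} applies with all $V_i,E_i\le m$, where $m=O(n)$. It gives
\[
\frac{R(N)}N=\frac{P(1/N)}{Q(1/N)},\qquad Q(x)=\prod_i\prod_{j<m}\bigl(1-j(q_i+1)x\bigr),
\]
where $P$ is a Laurent polynomial with exponents $O(n)$.

On $[0,1/N_0]$ we have $1/2\le Q\le1$, $Q'=O(n^2)$ and $Q''=O(n^4)$. Since $|\tr_0f(z)|\le N$, we have $P(1/N)=O(1)$ for $N\ge N_0$. In particular $P$ is a polynomial. Markov's inequality on this interval gives $\|P'\|_\infty=O(n^2N_0)\|P\|_\infty$, while the gaps between the points $1/N$ are $O(N_0^{-2})$. Hence $\|P\|_\infty=O(1)$, $\|P'\|_\infty=O(n^6)$ and $\|P''\|_\infty=O(n^{12})$. Taylor's formula yields
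\begin{equation}\label{eq:taylor}
Z_N\,\E\tr_0f(z)=N\alpha+\alpha'+O(n^{12}/N),\qquad\alpha=O(1),\quad\alpha'=O(n^6).
\end{equation}
For $N<N_0$ this estimate holds trivially.

Taking $f$ linear, we see that $Z_N\E\tr_0h$ has such an expansion for every $h\in H_\phi$. Its two coefficients are linear in $h$. The first is $\tau(h)$, by corollary \ref{cor:powers} and $Z_N\to1$. Call the second $u(h)$. Finally, the $n$-th Chebyshev coefficient of a smooth $f$ on $I$ is $O(n^{-14}\|f\|_{C^{14}})$. So \eqref{eq:taylor} may be summed over the Chebyshev expansion.
\end{proof}

\begin{lem}\label{lem:support}
Let $z\ne0$ be self adjoint and $\rho=\|z\|_B$. Suppose that for each $\rho'>\rho$ we have $u(z^{2n})\le\rho'^{2n}$ for infinitely many $n$. Then $\nu_z$ is supported in $[-\rho,\rho]$, and $\limsup|u(z^n)|^{1/n}\le\rho$.
\end{lem}

\begin{proof}
If $f\ge0$ vanishes on $[-\rho,\rho]$, then $\tau(f(z))=0$, and $\nu_z(f)=\lim\E\tr_0f(z)\ge0$. So $\nu_z$ is a positive measure outside $[-\rho,\rho]$.

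Take a smooth function $0\le\varphi\le1$, equal to $1$ near $[-\rho,\rho]$ and supported in $[-\rho',\rho']$. Then $\nu_z(\varphi x^n)=O(n^{14}\rho'^n)$. Hence $\nu_z((1-\varphi)x^{2n})=O(n^{14}\rho'^{2n})$ for infinitely many $n$, and the measure has no mass outside $[-\rho',\rho']$. This proves the first claim. The second follows, since now $u(z^n)=\nu_z(\varphi x^n)$.
\end{proof}

\section{Proof of the Main Theorem}

Choose a subsequence of $N$ along which $\E\pow(w)$ converges for every $w$. Define a linear functional $v$ by $v(h_w)=\lim\E\pow(w)$ for $w\ne1$, and $v(1)=|u(1)|$. By proposition \ref{prop:prim}, for $w\ne1$,
\[
u(h_w)=\lim\bigl(\E\prim(w)-q_w+\E\pow(w)\bigr)\le v(h_w).
\]
Thus $u\le v$ and $0\le v$ on the basis. Consequently $\tilde u=2v-u$ satisfies $|u(h_w)|\le\tilde u(h_w)$ for all $w$.

Let $y\ne0$ be self adjoint and nonnegative. By corollary \ref{cor:powers},
\[
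u(y^n)\le v(y^n)\le n^{O(1)}\|y\|_B^n .
\]
So lemma \ref{lem:support} applies to $y$, and bounds $|u(y^n)|$ as well. We conclude that
\begin{equation}\label{eq:tilde}
\limsup_n\tilde u(y^n)^{1/n}\le\|y\|_B .
\end{equation}

Now let $z\ne0$ be any self adjoint element of $H_\phi$, and let $\rho'>\rho=\|z\|_B$. Replace the coefficients of $z^{2m}$ by their absolute values, and call the result $y$. By lemma \ref{lem:RD},
\[
\|y\|_B=O(m^{3/2})\|z^{2m}\|_2=O(m^{3/2})\rho^{2m}.
\]
Fix $m$ so large that $\|y\|_B<\rho'^{2m}$. The coefficients of $z^{2mn}$ are dominated by those of $y^n$. So \eqref{eq:tilde} gives $u(z^{2mn})\le\tilde u(y^n)\le\rho'^{2mn}$ for large $n$. By lemma \ref{lem:support}, $\nu_z$ is supported in $[-\rho,\rho]$.

For $0<\epsilon<1$ take a smooth $f\ge0$ which vanishes for $|x|\le\rho+\epsilon/2$, equals $1$ for $|x|\ge\rho+\epsilon$, and has $\|f\|_{C^{14}}=O(\epsilon^{-14})$. Proposition \ref{prop:trace} gives
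\[
\Pb\bigl(\|z\|_X\ge\rho+\epsilon\bigr)\le\E\tr_0f(z)=O_z(\epsilon^{-14}/N).
\]
With $z=h^*h$ this is the upper bound of theorem \ref{thm:main} for $h\in H_\phi$.

For the lower bound, corollary \ref{cor:powers} shows that $N^{-1}\tr_0z\to\tau(z)$ in probability for every $z$. Apply this to $\|h\|_X^{2n}\ge N^{-1}\tr_0(h^*h)^n$, and let $n\to\infty$.

It remains to pass to $H$. Every subsequence has a further subsequence along which, almost surely, $\|h\|_X\to\|h\|_B$ for all $h\in H_\phi$ with coefficients in $\mathbb{Q}(i)$, and hence for all $h\in H_\phi$. The completion of $H_\phi$ in $\|\cdot\|_B$ then embeds into the product of the matrix algebras of the complexes, modulo null sequences. An embedding of $C^*$-algebras is isometric on matrices as well. Since this holds along all further subsequences, the norms of matrices over $H_\phi$ converge. By section \ref{sec:gluing}, this completes the proof of theorem \ref{thm:main}.\qed

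\section{Application: Distances in a Random Quotient}

\begin{proof}[Proof of corollary \ref{cor:distance}]
Let $S_n=\sum_{l(w)=n}q_w$. This sequence is submultiplicative, so $S_n\ge\omega^n$. By lemma \ref{lem:RD}, the averaging operator $A=S_n^{-1}\sum_{l(w)=n}h_w$ has $\|A\|_B=O(n^{3/2})\omega^{-n/2}$.

Given $\epsilon>0$, fix $n$ so large that theorem \ref{thm:main} gives $\|A\|_X\le\omega^{-n(1-\epsilon)/2}$ with probability $1-o(1)$. Then $X$ is connected, and for every chamber $C$,
\[
\sum_{C'}\bigl|A^j1_C(C')-1/N\bigr|\le N^{1/2}\omega^{-jn(1-\epsilon)/2}.
\]
The function $A^j1_C$ is supported within distance $jn$ of $C$. Since $\epsilon$ is arbitrary, a ball of radius $(1+o(1))\log_\omega N$ contains all but $o(N)$ chambers. Any two such balls meet, which bounds the diameter. A ball of radius $(1-\epsilon)\log_\omega N$ has $o(N)$ chambers already in $B$.
\end{proof}

\section{Chambers with Few Sides}\label{sec:short}

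\begin{proof}[Proof of proposition \ref{prop:short}]
Put $a=q+1$, and let $K$ be the stabilizer of a partition into blocks of size $a$. Use one partition for all the even colors. For each odd color choose any of the $|K|/|\Aut\Omega_0|$ partitions which form the required residues with it. By the correspondence of section \ref{sec:gluing}, the number of closing gluings is at least
\[
|K|^{k/2-1}\ge e^{-O(N)}N^{kN/(3a)}.
\]

Call a panel \emph{clean} if no two of its chambers share another panel. Consider a closing gluing in which at least $99\%$ of the $kN/a$ panels are clean. Select each panel independently with probability $1/4$. For a clean panel, the probability that none of its chambers has all its other panels selected is $(1-4^{1-k})^a\le e^{-4}<0.02$. Add these panels, and the panels which are not clean, to the selection. For some outcome, this gives a set of at most $0.28kN/a$ panels.

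The gluing on this set determines how the remaining panels are matched, because each chamber closes up. So there are at most $e^{O(N)}N^{0.28kN/a}$ such gluings, which is a negligible fraction of all.

Hence, with probability $1-o(1)$, at least $1\%$ of the panels are not clean. For some non adjacent colors $s_i,s_j$, the $a$-regular bipartite graph whose vertices are the panels of these colors, and whose edges are the chambers, then has a positive proportion of double edges. Its adjacency operator belongs to $H$. On $B$ this graph is a forest, and the operator has norm $2\sqrt q$.

Ab\'ert, Glasner and Vir\'ag \cite{AGV} proved that $(q+1)$-regular graphs whose spectral measures concentrate on $[-2\sqrt q,2\sqrt q]$ converge locally to the tree. So for at least one pair $s_i,s_j$, the norm on $L_2^{00}(X)$ does not tend to $2\sqrt q$ in probability.
\end{proof}

\end{document}
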